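\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Linear response in typical families of chaotic attractors\\ with dominant unstable directions}
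\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ruelle's formula for linear response, and the algorithms that evaluate it, rest on uniform hyperbolicity. Most chaotic systems lack this property, because they have nearly neutral directions that stretch, contract and fold along an orbit. This paper proves that linear response typically survives such directions. The only dynamical hypothesis is that some directions expand much faster than all the others can grow. The others may be of any number and need not split further, and tangencies and critical points are allowed. For almost every smooth family of this kind, and at every parameter value, smooth ensembles converge exponentially, up to a period, to combinations of finitely many physical measures. Long-term averages are $C^k$ in the parameters wherever the number of these measures is locally constant, hence on an open dense set, with $k$ growing linearly in the ratio of the two growth rates. Where the physical measure is unique and mixing, Ruelle's series converges exponentially to the derivative. Near the time-one map of any geodesic flow in negative curvature, in any dimension, this last conclusion holds at every parameter of almost every family. The proof combines a space-splitting of the tangent equation with the observation that a frozen random perturbation acts as fresh noise at any place that an orbit visits only once.
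\end{abstract}

\section{Introduction}
\label{sec:intro}
A chaotic system has \emph{linear response} if its long-term averages are differentiable functions of its parameters. For uniformly hyperbolic attractors, Ruelle \cite{ruelle} proved this and expressed the derivative as a series; Gou\"ezel and Liverani \cite{gl} gave a spectral proof that also yields higher derivatives. The terms of the series are small averages of exponentially large quantities. The space-split sensitivity (S3) algorithm of Chandramoorthy and Wang \cite{cw} removes this ill-conditioning by integrating by parts along unstable manifolds. Higher-dimensional unstable manifolds are treated in \cite{cj,sw}, and by a different decomposition in \cite{ni}.

The purpose of these algorithms is to differentiate the statistics of turbulent flows and climate models, which are not uniformly hyperbolic. For such systems it is not known whether there is a derivative to compute. In one dimension there often is not \cite{baladi}. The chaotic hypothesis of Gallavotti and Cohen \cite{gc}, the heuristic analysis of tangencies by Ruelle \cite{ruelle-tang}, and the studies of Wormell and Gottwald \cite{wg} all suggest that a typical system that is chaotic enough responds smoothly anyway.

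The obstacle is the presence of nearly neutral directions. Tangent vectors in these directions need not decay, so they cannot be handled as stable. The invariant measure is not known to be smooth along them, so they cannot be integrated by parts. Their number of positive Lyapunov exponents may change from one orbit to another. In general even the existence of long-term averages is then in question.

In this paper we prove a version of the expected statement. ``Chaotic enough'' means that a cone of $u$-dimensional planes is expanded at a rate $\lambda$ that is large compared with the fastest growth rate $\kappa$ transverse to these planes. This is a $C^1$-open condition, and it says nothing else about the transverse dynamics. ``Typical'' means almost every perturbation drawn from an explicit probability measure on arbitrarily $C^\infty$-small perturbations. The perturbation is drawn once and then fixed, so the resulting system is deterministic.

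\section{Prior work on response beyond uniform hyperbolicity}
\label{sec:prior}
Dolgopyat \cite{dolgopyat} proved that the statistics are differentiable \emph{at} a rapidly mixing partially hyperbolic map with isometric center, such as the time-one map of a geodesic flow in negative curvature. That theorem does not give a derivative at nearby maps, whose center is no longer isometric. Zhang \cite{zhang} obtained smooth response on open sets of endomorphisms of the two-torus, near rotation extensions of linear expanding circle maps. He also constructed partially hyperbolic diffeomorphisms at which linear response fails. Alves and Bahsoun \cite{ab} treat skew products with contracting fibres.

More is known about existence and mixing of physical measures. Finiteness holds under sign conditions on the center exponents \cite{bv,abv} or under expansion on average \cite{cosy}. Tsujii \cite{tsujii} proved it for generic partially hyperbolic surface endomorphisms, and Castorrini and Liverani \cite{cl} obtained quasi-compactness in that setting from transversality. Recently Tsujii and Zhang \cite{tz} obtained a physical measure and exponential mixing for all small perturbations of the time-one map of a generic volume-preserving Anosov flow in dimension three. The conclusions of \cite{zhang,tz} hold on open sets, and in that respect they are stronger than ours. To our knowledge, no earlier result gives linear response for typical systems whose center has arbitrary dimension and exponents of arbitrary sign. We use no transversality condition, no stable foliation and no invertibility.

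Several of our tools are borrowed. The vector field in section \ref{sec:split}, which keeps the variation of an orbit orthogonal to the unstable plane, is a finite-time form of the regularized tangent solution of \cite{cw}. Weighting Fourier modes according to cones is due to Baladi and Tsujii \cite{bt}. Random perturbations were used to establish typical properties of partially hyperbolic maps in \cite{tsujii}. Moving a derivative onto the density of the noise is the standard source of linear response for stochastic systems; see for instance \cite{hm}. Operator renewal equations go back to Sarig \cite{sarig}. The new step is Proposition \ref{prop:moment}, which applies the stochastic argument to a deterministic map with an error that is exponentially small at a rate comparable to $\lambda$.

Section \ref{sec:setup} describes the setting and section \ref{sec:main} states the results. Section \ref{sec:split} develops the space-splitting estimates, and section \ref{sec:average} contains the probabilistic argument. The two theorems are proved in sections \ref{sec:proof1} and \ref{sec:proof2}. Section \ref{sec:conclusion} discusses computation and the limits of the results.

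\section{Preliminaries and problem setup}
\label{sec:setup}
Smooth means $C^\infty$. Let $V\subset\R^m$ be a bounded open set and $S\subset\R^\ell$, $\ell\ge1$, a closed ball of parameters. We consider maps $f_s(x)\in\R^m$ that are smooth in $(s,x)$ near $S\times\overline V$. Observables are smooth functions near $\overline V$.

\subsection{Physical measures and long-term averages}
The basin of a probability measure $\mu$ for a map $T:V\to V$ is the set of $x$ with $\frac1N\sum_{n<N}\delta_{T^nx}\to\mu$ weakly. The measure is \emph{physical} if its basin has positive Lebesgue measure. For a family $T_s$, an observable $J$ and an initial density $\rho\in C_c^\infty(V)$, we set
\[
 \langle J\rangle_\rho(s)=\lim_{N\to\infty}\frac1N\sum_{n<N}\int J\circ T_s^n\,\rho\,dx
\]
when the limit exists. We call $s$ a \emph{mixing parameter} if there is a probability measure $\mu_s$ such that $\int J\circ T_s^n\,\rho\,dx\to\mu_s(J)\int\rho\,dx$ for all $J$ and $\rho$.

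\subsection{Dominant unstable directions}
Let $\Gr$ be the Grassmannian of $u$-planes in $\R^m$, where $1\le u<m$.

\begin{definition}
\label{def:dom}
Let $0<\kappa<\lambda$. The family $f_s$ is \emph{$(u,\lambda,\kappa)$-dominated} if there is an open set $\cC\subset V\times\Gr$, projecting onto $V$, such that for all $s\in S$ and all $(x,E)$ in the closure of $\cC$, with $df=df_s(x)$:
\begin{enumerate}
\item[(D1)] $|df\,v|>e^{\lambda}|v|$ for all nonzero $v\in E$;
\item[(D2)] $(f_s(x),df\,E)\in\cC$;
\item[(D3)] $\dist(df\,v,\,df\,E)<e^{\kappa}|v|$ for all nonzero $v\perp E$.
\end{enumerate}
\end{definition}

Condition (D3) is only an upper bound. Transverse to $E$ the map may expand, contract or be singular.

\subsection{Typical families}
Fix $\beta\in C_c^\infty((-2,2)^m)$ with $\beta=1$ on $[-1,1]^m$, and a smooth probability density $p$ supported in the unit ball of $\R^m$. Let $\omega_{l,i}$, for $l\ge0$ and $i\in\Z^m$, be independent random vectors with density $p$. For $\varepsilon>0$ put $\varepsilon_l=\varepsilon e^{-l^2}$ and
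\begin{equation}
\label{eq:random}
 \omega(x)=\sum_{l\ge0}\varepsilon_l\sum_{i\in\Z^m}\beta(2^lx-i)\,\omega_{l,i},
 \qquad T_s(x)=f_s\big(x+\omega(x)\big).
\end{equation}
The field $\omega$ does not depend on $s$ or on time. For every choice of $|\omega_{l,i}|\le1$ and every $j$ we have $\|\omega\|_{C^j}\le C_j\varepsilon$.

Let $f_s$ be dominated. We call $\varepsilon$ \emph{small} if the following holds for all such choices of coefficients; by compactness it does for all $\varepsilon$ below a positive threshold. The family $T_s$ satisfies (D1)--(D3) with the same $\cC$. The images in (D2) lie in a fixed compact set $\cC_0\subset\cC$, whose projection to $V$ we call $\Lambda$. Finally, $f_s$ maps the $2C_0\varepsilon$-neighborhood $V^+$ of $V$ into $V$.

\subsection{Maps of manifolds}
\label{sec:manifolds}
Definition \ref{def:dom} makes sense for a relatively compact open subset $V_M$ of a Riemannian manifold $M$, with planes and vectors tangent to $M$. By Nash's theorem we may embed $M$ isometrically in $\R^m$, with $m$ depending only on $\dim M$. Let $\pi$ be the nearest-point projection onto $M$. Along $M$ its derivative is an orthogonal projection. Hence $f_s\circ\pi$ is $(u,\lambda,\kappa)$-dominated, with $\cC$ a small neighborhood in $\R^m\times\Gr$ of the original cone.

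The perturbed map is $T_s=f_s\circ\pi\circ(\mathrm{id}+\omega)$, and its restriction to $M$ is a $C^\infty$-small perturbation of $f_s$. For small $\varepsilon$, the map $\pi\circ(\mathrm{id}+\omega)$ is a submersion that does not depend on $s$, and it restricts to an embedding of $V_M$. So every smooth compactly supported density on $V_M$ has the same image under it as some $\rho\in C_c^\infty(V)$. Our statements about averages therefore pass to $M$. When $V_M=M$, so do those about physical measures.

\section{Main results: smooth response and Ruelle's formula}
\label{sec:main}

\begin{theorem}
\label{thm:main}
Let $k\ge1$, and let $f_s$ be a $(u,\lambda,\kappa)$-dominated family with
\begin{equation}
\label{eq:gap}
 u\lambda\ \ge\ 10^4\,(m+\ell+k)\,\kappa .
\end{equation}
For every small $\varepsilon$ and almost every $\omega$, the family $T_s$ has the following properties, for all observables $J,H$ and all $\rho\in C_c^\infty(V)$.
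\begin{enumerate}
\item For every $s\in S$, the map $T_s$ has a finite number $r(s)$ of physical measures, and their basins cover almost all of $V$. There is an integer $d=d(s)\ge1$ such that $\int J\circ T_s^{dn}\rho\,dx$ converges exponentially fast as $n\to\infty$.
\item Every $s_0\in S$ has a neighborhood on which $r(s)\le r(s_0)$, and on which there is a $C^k$ function that equals $\langle J\rangle_\rho(s)$ whenever $r(s)=r(s_0)$. In particular, $\langle J\rangle_\rho$ is $C^k$ on the set where $r$ is locally constant. This set is open and dense, and contains every parameter with a unique physical measure.
\item The mixing parameters form an open subset of $S$. On it, $\mu_s$ is the unique physical measure, and $\mu_s(H\cdot J\circ T_s^n)-\mu_s(H)\mu_s(J)$ decays exponentially. The functions $s\mapsto\int J\circ T_s^n\rho\,dx$ converge exponentially fast, locally in $C^k$. Moreover
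\begin{equation}
\label{eq:ruelle}
 \partial_s\,\mu_s(J)=\sum_{n=0}^\infty\int d(J\circ T_s^n)(T_sx)\cdot\partial_sT_s(x)\;d\mu_s(x),
\end{equation}
and the series converges exponentially fast.
\end{enumerate}
\end{theorem}

A condition on $r$ in part 2 is natural, since averages can jump when an attractor disappears. The next result gives a class of systems in which this never happens.

\begin{theorem}
\label{thm:flow}
Let $g^t$ be a smooth transitive Anosov flow on a closed manifold $M$, and suppose that the sum of its strong stable and strong unstable bundles is not integrable. This includes the geodesic flow of every closed negatively curved manifold. For all $k,\ell\ge1$, there are an embedding of $M$ and a $C^1$ neighborhood $\mathcal U$ of $g^1$ with the following property. For every smooth $\ell$-parameter family of diffeomorphisms $f_s\in\mathcal U$, all sufficiently small $\varepsilon$ and almost every $\omega$, \emph{every} $s\in S$ is a mixing parameter and Theorem \ref{thm:main} applies. Thus each diffeomorphism $T_s|_M$ has a unique physical measure $\mu_s$, which mixes exponentially, $\mu_s(J)$ is $C^k$ on all of $S$, and \eqref{eq:ruelle} holds.
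\end{theorem}

Theorem \ref{thm:main} also shows that any dissipative system, such as a H\'enon or quadratic map, acquires smooth response when it is typically coupled to one sufficiently chaotic deterministic variable. The coupling may be arbitrarily weak and may act in both directions.

\begin{corollary}
\label{cor:driven}
Let $U$ be a bounded open subset of a Euclidean space, and let $g_s:S^1\times\overline U\to U$ and $g'_s:S^1\times\overline U\to\R$ be arbitrary smooth families. Given $k$, let $N$ be a sufficiently large integer, and put
\[
 f_s(\phi,x)=\big(N\phi+g'_s(\phi,x),\ g_s(\phi,x)\big).
\]
For all sufficiently small $\varepsilon$ and almost every $\omega$, the long-term averages of $T_s$ exist for all $s$, and are $C^k$ on an open dense subset of $S$.
\end{corollary}

\section{Space-splitting along the dominant directions}
\label{sec:split}
The estimates of this section are deterministic. They are uniform in $s$ and in the coefficients $|\omega_{l,i}|\le1$.

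An \emph{admissible disc} is a smooth immersion $\gamma$ of a bounded open subset of $\R^u$ such that $(\gamma(z),\operatorname{im}d\gamma(z))\in\cC$ for all $z$. Constants may depend on bounds for the derivatives of $\gamma$ and on a lower bound for the singular values of $d\gamma$. We allow translations $y\in\R^m$ that keep the disc admissible, write $\vartheta=(s,y)$, and set
\[
 x_0=\gamma(z)+y,\qquad x_{t+1}=T_s(x_t),\qquad E_t=\operatorname{im}\partial_zx_t,\qquad G_n=(n+1)e^{\kappa n}.
\]

\subsection{Derivatives of an orbit with a pinned endpoint}
Fix a final time $n\ge0$ and a base point $(z,\vartheta)$. Let $w$ be the orthogonal projection of $x_n$ onto the plane $E_n$ of the base point, in orthonormal coordinates. Then $(w,\vartheta)$ are local coordinates near the base point. Write $dz=\cJ\,dw$. The symbol $\partial^j$ denotes any partial derivative of order $j$ in $(w,\vartheta)$, and $\partial_w^j$ any such derivative in $w$ alone.

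\begin{lemma}
\label{lem:pinned}
For $j\ge1$ and $0\le t\le n$, the following bounds hold at the base point, with $C_j$ independent of $n$ and $t$:
\begin{align}
 |\partial_w^jx_t|+|\partial_w^jE_t|&\le C_je^{-\lambda(n-t)},& |\partial_w^jz|&\le C_je^{-\lambda n},& |\partial^j_w\log\cJ|&\le C_j,\label{eq:pure}\\
 |\partial^jx_t|+|\partial^jE_t|&\le C_jG_n^{2j-1},& |\partial^jz|&\le C_jG_n^{2j-1},& |\partial^j\log\cJ|&\le C_jG_n^{2j}.\label{eq:mixed}
\end{align}
\end{lemma}

\begin{proof}
We use induction on $j$. The vectors $v_t=\partial^jx_t$ solve
\[
 v_0=d\gamma\,\partial^jz+F_0,\qquad v_{t+1}=dT\,v_t+F_{t+1},\qquad \pr_{E_n}v_n=\partial^jw .
\]
For $j=1$ the forcing $F_t$ is bounded, and it vanishes for a $w$-derivative. For $j\ge2$, $F_{t+1}$ is a sum of bounded multilinear forms in at least two derivatives of $(s,x_t)$, of total order $j$. The same holds for $F_0$, with derivatives of $z$.

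Split $v_t=v_t^\parallel+v_t^\perp$ along $E_t$ and $E_t^\perp$. By (D3) and (D1),
\begin{equation}
\label{eq:sweep}
 |v_t^\perp|\le\sum_{i\le t}e^{\kappa(t-i)}|F_i|,\qquad
 |v_t^\parallel|\le e^{-\lambda(n-t)}|\partial^jw|+C\sum_{i=t}^ne^{-\lambda(i-t)}\big(|v_i^\perp|+|F_i|\big).
\end{equation}
Hence $\max|v_t|\le1+CG_n\max|F_t|$. By induction $|F_t|\le CG_n^{2j-2}$, and \eqref{eq:mixed} follows for $x_t$.

For a first-order $w$-derivative, \eqref{eq:sweep} gives $|v_t|\le e^{-\lambda(n-t)}$. For a higher $w$-derivative we have $\partial^j_ww=0$, and $|F_t|\le Ce^{-2\lambda(n-t)}$ by induction. Since $\kappa<\lambda$, \eqref{eq:sweep} gives $|v_t^\perp|\le Ce^{-2\lambda(n-t)}$ and then $|v_t|\le Ce^{-\lambda(n-t)}$. In both cases the bound for $z$ follows from $|\partial^jz|\le C(|v_0|+|F_0|)$.

The plane $E_0$ is a smooth function of $z$, and $E_{t+1}$ is a smooth function of $(s,x_t,E_t)$. Represent nearby planes as graphs over the planes of the base orbit. The derivative of $E_{t+1}$ with respect to $E_t$ then has norm at most $e^{\kappa-\lambda}<1$. Therefore
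\[
 |\partial^jE_{t+1}|\le e^{\kappa-\lambda}|\partial^jE_t|+C|\partial^j(s,x_t)|+|F'_{t+1}|,
\]
where $F'_{t+1}$ is a sum of products of at least two lower-order derivatives of $(s,x_t,E_t)$. Summing the geometric series proves both bounds for $E_t$, again by induction.

Finally, $-\log\cJ$ is the sum of the logarithms of the $u$-dimensional Jacobians of $d\gamma$, of $dT|_{E_t}$ for $t<n$, and of the projection of $E_n$ onto the base plane. These $n+2$ terms are uniformly smooth functions of $z$, of $(s,x_t,E_t)$, and of $E_n$. Adding their derivatives gives the bounds for $\log\cJ$.
\end{proof}

\subsection{Integration by parts}
For a function $H$ of $(x_0,\dots,x_n)$, the norm $\|H\|_{C^j}$ is taken with respect to the norm $\max_t|x_t|$ on sequences.

\begin{lemma}
\label{lem:split}
Suppose that $H(x_0,\dots,x_n)$ has compact support in $z$ within the admissible disc, locally uniformly in $\vartheta$. Then
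\[
 \Big|\partial_\vartheta^j\int H(x_0,\dots,x_n)\,dz\Big|\le C_j\,G_n^{3j}\,\|H\|_{C^j}.
\]
\end{lemma}

\begin{proof}
For each component $\vartheta_i$ there is a unique vector field $D=\partial_{\vartheta_i}+Y\cdot\partial_z$ with $Dx_n\perp E_n$. Taking divergences with respect to $dz\,d\vartheta$, we have
\begin{equation}
\label{eq:s3}
 \partial_{\vartheta_i}\int g\,dz=\int(Dg+g\dv D)\,dz
\end{equation}
for compactly supported $g$. We apply this $j$ times, and estimate the integrand at each point in the coordinates $(w,\vartheta)$ based at that point. There
\[
 D=\partial_{\vartheta_i}+Y'\cdot\partial_w,\qquad Y'=-(\partial_wx_n)^{+}\,\partial_{\vartheta_i}x_n,\qquad \dv D=\partial_w\cdot Y'+D\log\cJ,
\]
where $+$ denotes the pseudoinverse. The matrix $\partial_wx_n$ inverts the projection of $E_n$ onto the base plane, so it is a smooth function of $E_n$.

Say that a function has weight $N$ if its derivatives of each order $q\ge0$ are $O(G_n^{2q+N})$. Weights add under products, and a partial derivative adds $2$. By \eqref{eq:mixed}, $Y'$ has weight $1$ and $\dv D$ has weight $3$. So the operator $D+\dv D$ adds at most $3$. The derivatives of $H(x_0,\dots,x_n)$ of order $q\le j$ are $O(G_n^{2q}\|H\|_{C^j})$, and the lemma follows.
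\end{proof}

The growth rate in Lemma \ref{lem:split} involves only $\kappa$. The fast expansion has been removed from it entirely.

\section{Averaging over the frozen perturbation}
\label{sec:average}

\subsection{Wave packets}
Cover $\Lambda$ by finitely many balls $O$ centered in $\Lambda$, of radius less than $1$. Choose them, and an angle $c_0>0$, so small that $O\times\{E'\}\subset\cC$ whenever $(x,E)\in\cC_0$, $x\in O$, and $E'$ is within angle $c_0$ of $E$. Take real $\theta_O\in C_c^\infty(O)$ with $\sum\theta_O^2=1$ on $\Lambda$. For an index $a=(O,\xi)$ with $\xi\in\Z^m$, let
\[
 \psi_a(x)=(2\pi)^{-m/2}\theta_O(x)e^{\ii\xi\cdot x},\qquad A=2+|\xi|.
\]
For a second index $b$ we write $B$ in place of $A$. Expanding $\theta_OJ$ in a Fourier series gives $J=\sum_aJ_a\psi_a$ on $\Lambda$, where $J_a=\int J\,\overline{\psi_a}\,dx$ decreases faster than any power of $A$.

Call $a$ \emph{conormal} if $\xi\perp E$ for some $E$ with $O\times\{E\}\subset\cC$, and \emph{transverse} otherwise. For transverse $a$,
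\begin{equation}
\label{eq:angle}
 |\pr_E\,\xi|\ge|\xi|\sin c_0>0\qquad\text{whenever }(x,E)\in\cC_0,\ x\in O.
\end{equation}
Otherwise a rotation by less than $c_0$ would make $E$ orthogonal to $\xi$.

\begin{lemma}
\label{lem:transverse}
Let $a$ be transverse, $n\ge1$ and $N\ge1$. Let $g(z)$ be compactly supported on an admissible disc, with $|\partial_w^jg|\le C_jN^j$ at every base point for all $j\ge0$. Then $|\int\psi_a(x_n)\,g\,dz|\le C_j'(N/A)^j$ for all $j$.
\end{lemma}

\begin{proof}
Where $x_n\in O$, let $Z$ be the vector field on the disc with $Zx_n=\pr_{E_n}\xi/|\pr_{E_n}\xi|^2$. Then $Z(\xi\cdot x_n)=1$. By \eqref{eq:pure} and \eqref{eq:angle}, the coefficients of $Z$ in the coordinate $w$, its divergence, and all their $w$-derivatives are $O(1/A)$. Integrate by parts $j$ times along $Z$.
\end{proof}

Call a collection of complex measures on $\Lambda$ \emph{regular} if their total variations are bounded and $|\nu(\psi_a)|\le C_jA^{-j}$ for all transverse $a$ and all $j$, uniformly over the collection. Regularity is preserved by convex combinations and weak limits. Lemmas \ref{lem:pinned} and \ref{lem:transverse} show that
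\begin{equation}
\label{eq:regular}
 \{H\cdot (T_s^n)_*\nu:\ n\ge1,\ s\in S\}\quad\text{is regular}
\end{equation}
whenever $H$ is an observable and $\nu$ is a smooth compactly supported density on an admissible disc. This is uniform over smoothly bounded sets of discs and densities. By a partition of unity and Fubini's theorem, \eqref{eq:regular} also holds for $\nu=\rho\,dx$ with $\rho\in C_c^\infty(V)$.

The rest of this section estimates the matrix elements
\[
 M_n(a,b)=\int\psi_a\circ T_s^n\ \overline{\psi_b}\,dx,\qquad n\ge1 .
\]

\subsection{Most orbits visit some place only once}
Given a large $n$, choose $l$ with $n^{-2}/2<2^{-l}\le n^{-2}$, and set $\delta=2^{-l}$ and $R=8\sqrt m\,\delta$. Let $\Sigma\subset\R^m$ have at most $n$ points. Call a time $t<n$ \emph{isolated} if $x_t$ is at distance greater than $R/2$ from $\Sigma$ and from every $x_{t'}$ with $t'<n$, $t'\neq t$.

\begin{lemma}
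\label{lem:isolated}
Let $\Delta$ be an admissible open ball in an affine $u$-plane, and let $\Delta'\subset\Delta$ lie at distance at least $r_1>0$ from its boundary. The points of $\Delta'$ with no isolated time have measure at most $Ce^{-u\lambda n/5}$. The constant depends on $r_1$, but not on $\Delta$, $\Sigma$, $s$ or $\omega$.
\end{lemma}

\begin{proof}
Let $Z_t(R')$ be the set of $z\in\Delta$ for which $x_t$ is within $R'$ of $\Sigma\cup\{x_0,\dots,x_{t-1}\}$. Call $t$ \emph{old} if $z\in Z_t(R)$, and \emph{new} otherwise. Suppose that no time is isolated. Each new time $t$ then has a later time $t'<n$ with $|x_t-x_{t'}|\le R/2$, and $t'$ is old. Two new times cannot share the same $t'$, since their points are more than $R$ apart. So at least $n/2$ times are old.

Let $d_t$ be the path metric on $\Delta$ induced by the immersion $x_t$. By (D1), $d_{t'}\le e^{-\lambda(t-t')}d_t$ for $t'\le t$. By \eqref{eq:pure}, the tangent plane $E_t$ and the logarithm of the Jacobian of $x_t$ are uniformly Lipschitz for $d_t$. So there is a uniform $r_0\in(0,1/4)$ such that, away from the boundary, each $d_t$-ball of radius $r_0$ is mapped to a nearly flat graph with bounded volume distortion. We take $r_0$ so small that $|x_t(z)-x_t(z')|\ge e^{-\lambda/2}d_t(z,z')$ on such a ball.

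If two points $z,z'$ of this ball both satisfy $|x_t-x_{t'}|\le2R$ for the same $t'<t$, then
\[
 (e^{-\lambda/2}-e^{-\lambda})\,d_t(z,z')\le4R .
\]
The same holds with a point of $\Sigma$ in place of $x_{t'}$. Hence $Z_t(2R)$ occupies a fraction at most $CnR^u$ of the ball. For $Y\subset Z_t(2R)$ away from the boundary, take a maximal $r_0$-separated subset of $Y$. The balls of radius $r_0$ about its points cover $Y$. Those of radius $r_0/2$ are disjoint and have comparable measure. Thus
\begin{equation}
\label{eq:onestep}
 |Y|\le CnR^u\,|\mathcal N_t(Y)|,
\end{equation}
where $\mathcal N_t(Y)$ is the $r_0$-neighborhood of $Y$ for $d_t$.

Let $\tau=\lceil\lambda^{-1}\log(1/R)\rceil$, and take times $0=t_0<t_1<\dots<t_N$ with gaps at least $\tau$. Define
\[
 Y_N=\Delta'\cap\bigcap_{q=1}^NZ_{t_q}(R),\qquad Y_{q-1}=\mathcal N_{t_q}(Y_q).
\]
Every point of $Y_q$ is within $d_{t_q}$-distance $r_0(R+R^2+\cdots)\le R/2$ of $Y_N$. Therefore $Y_q\subset Z_{t_q}(2R)$ for $q\ge1$. Also, for large $n$, all the sets and balls involved stay at distance at least $r_1/2$ from the boundary of $\Delta$. Iterating \eqref{eq:onestep} gives $|Y_N|\le(CnR^u)^N|\Delta|\le(Cn^{-u})^N|\Delta|$.

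If at least $n/2$ times are old, then some residue class modulo $\tau$ contains $N=\lceil n/(2\tau)\rceil-1$ old times that are at least $\tau$. There are at most $\tau2^{n/\tau+1}=e^{o(n)}$ choices of these times. Since $\tau\sim2\lambda^{-1}\log n$, the total measure is at most $e^{-u\lambda n/4+o(n)}$.
\end{proof}

\subsection{A second moment estimate}
From now on, constants may depend on $\varepsilon$.

\begin{proposition}
\label{prop:moment}
For every index $a$, every conormal $b$, every $s\in S$ and all $j,n\ge1$,
\[
 \EE\,|M_n(a,b)|^2\le C_j\,e^{C_j\log^2n}\,\big(G_n^3/B\big)^j+C\,e^{-u\lambda n/5}.
\]
\end{proposition}

\begin{proof}
The matrix elements are bounded, so we may assume that $n$ is large. Write $\overline{M_n(a,b)}$ as an integral over the initial point $x_0'$ of a second orbit $x'_t$. It suffices to bound $\EE[\overline{\psi_a(x_n')}M_n(a,b)]$ for each fixed $x'_0$.

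Let $b=(O,\xi)$, and choose $E\perp\xi$ with $O\times\{E\}\subset\cC$. Write $x_0=y+z$ with $y\in E^\perp$ and $z\in E$. Up to a constant, the quantity to be bounded is
\begin{equation}
\label{eq:Psi}
 \int_{E^\perp}e^{-\ii\xi\cdot y}\,\Psi(y)\,dy,\qquad
 \Psi(y)=\EE\int_E\theta_O(x_0)\,\psi_a(x_n)\,\overline{\psi_a(x_n')}\,dz .
\end{equation}
We show that $\Psi$ is a smooth function plus an exponentially small error.

\emph{Selecting a time and a cube.} Let $\sigma:\R^m\to[0,1]$ be smooth, equal to $0$ on $|x|\le3\sqrt m$ and to $1$ on $|x|\ge4\sqrt m$. Let $\varphi$ be smooth and supported in $[-1,1]^m$, with $\sum_{i\in\Z^m}\varphi(\cdot-i)=1$. With all times ranging over $0,\dots,n-1$, set
\[
 g_t=\prod_{t'\ne t}\sigma\Big(\frac{x_t-x_{t'}}\delta\Big)\prod_{t'}\sigma\Big(\frac{x_t-x'_{t'}}\delta\Big),\qquad
 \chi_{t,i}=\varphi\Big(\frac{x_t}\delta-i\Big)\,g_t\prod_{t'<t}(1-g_{t'}).
\]
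Insert the identity $1=\prod_t(1-g_t)+\sum_{t,i}\chi_{t,i}$ into $\Psi$. The first term vanishes if there is an isolated time for $\Sigma=\{x'_0,\dots,x'_{n-1}\}$. By Lemma \ref{lem:isolated}, applied for each $\omega$ and $y$, it contributes at most $Ce^{-u\lambda n/5}$. Let $\Psi_{t,i}$ be the contribution of $\chi_{t,i}$. There are $O(n\delta^{-m})$ such terms.

\emph{Integrating over one coefficient.} Condition on all the coefficients except $\omega_{l,i}$. Let $\omega^0$ and $T^0$ be the field and the map obtained by setting this coefficient to zero. Define two modified sequences as follows. Let $\hat x'$ be the $T^0$-orbit of $x'_0$. Let $\hat x_0,\dots,\hat x_t$ be the $T^0$-orbit of $x_0$, put
\begin{equation}
\label{eq:eta}
 \eta=\hat x_t+\omega^0(\hat x_t)+\varepsilon_l\,\omega_{l,i}\in V^+,\qquad \hat x_{t+1}=f_s(\eta),
\end{equation}
and continue with $T^0$ up to time $n$.

Suppose that $\chi_{t,i}$ is nonzero on the true pair of sequences, or on the modified pair. For that pair, the point of the first sequence at time $t$ lies in $\delta i+[-\delta,\delta]^m$, where the bump $\beta(2^lx-i)$ equals $1$. All the other points of both sequences at times less than $n$ lie outside the support of this bump. By induction on time, the true and modified sequences coincide. We may therefore put the modified sequences in the integrand of $\Psi_{t,i}$ without changing it.

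Now change variables from $\omega_{l,i}$ to $\eta$. For fixed $\eta$, neither $\hat x'$ nor $\hat x_{t+1},\dots,\hat x_n$ depends on $(y,z)$. The conditional expectation becomes
\[
 \int_{V^+}\psi_a(\hat x_n)\,\overline{\psi_a(\hat x'_n)}\,\Big[\int_EH_\eta(\hat x_0,\dots,\hat x_t)\,dz\Big]\,d\eta,
 \qquad
 H_\eta=\theta_O(\hat x_0)\,\chi_{t,i}\;\varepsilon_l^{-m}\,p\Big(\frac{\eta-\hat x_t-\omega^0(\hat x_t)}{\varepsilon_l}\Big).
\]
The oscillating factor $\psi_a$ is now outside the inner integral.

The function $g_t\prod_{t'<t}(1-g_{t'})$ is affine in each of at most $2n^2$ occurrences of $\sigma$, and takes values in $[0,1]$ when these vary over $[0,1]$. Hence its $C^j$ norm is at most $C_j(n^2/\delta)^j$. Since $\varepsilon_l^{-1}\le Ce^{C\log^2n}$, we obtain $\|H_\eta\|_{C^j}\le C_je^{C_j\log^2n}$. Lemma \ref{lem:split}, applied to the map $T^0$ with final time $t$, gives
\[
 \|\Psi_{t,i}\|_{C^j(E^\perp)}\le C_je^{C_j\log^2n}\,G_n^{3j}.
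\]
These functions are supported in a fixed bounded set. Integrate by parts $j$ times in \eqref{eq:Psi}, and sum over $t$ and $i$.
\end{proof}

\subsection{Bounds that hold for all parameters}
Put
\[
 h=m+\ell+k,\qquad \Theta=\frac{700\,h}{u\lambda},\qquad n_a=\lceil\Theta\log A\rceil .
\]
By \eqref{eq:gap} we have $3\kappa\Theta\le0.21$. Consequently
\begin{equation}
\label{eq:scales}
 G_{n_a}^3\le CA^{1/4},\qquad e^{\lambda n_a}\ge A^{10},\qquad e^{-u\lambda n_a/5}\le A^{-140h}.
\end{equation}
This is the only use of \eqref{eq:gap}. We write $\|\cdot\|_k$ for the norm of $C^k(S)$.

\begin{lemma}
\label{lem:matrix}
Let $1\le t\le n_a$. For all $a,b$ we have $\|M_t(a,b)\|_k\le CA^{2k}B^k$. Moreover, $\|M_t(a,b)\|_k\le C_j(AB)^{-j}$ for every $j$ in each of the following cases:
\begin{enumerate}
\item[(i)] $b$ is conormal and $B\ge A^{3/2}$;
\item[(ii)] $a$ is transverse and $b$ is conormal;
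\item[(iii)] $a$ is transverse and $B\le A^{3/4}$;
\item[(iv)] $a$ is transverse, $B\le A^{10}$ and $t=n_a$.
\end{enumerate}
Finally, for almost every $\omega$ there is a constant $C(\omega)$ such that
\begin{equation}
\label{eq:as}
 \|M_{n_a}(a,b)\|_k\le C(\omega)A^{-30h}\qquad\text{for all $a$ and all conormal $b$ with }A^{1/2}\le B\le A^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Slice the ball of $b$ into parallel flat admissible discs. If $b$ is conormal, take them orthogonal to its frequency. Lemma \ref{lem:split} and \eqref{eq:scales} give
\begin{equation}
\label{eq:crude}
 \|M_t(a,b)\|_{C^j(S)}\le C_j\big(A^{1/4}(A+B)\big)^j,
\end{equation}
which implies the first claim. The Sobolev embedding and interpolation on $S$ give
\begin{equation}
\label{eq:interp}
 \|g\|_k\le C\,\|g\|_{L^2(S)}^{1/2}\,\|g\|_{C^{2(k+\ell)}(S)}^{1/2}.
\end{equation}
So in cases (i)--(iv) it is enough to bound the supremum over $s$.

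For conormal $b$, apply Lemma \ref{lem:split} to the $y$-derivatives of $\int\psi_a(x_t)\theta_O(x_0)\,dz$, and integrate by parts in $y$. This gives $|M_t(a,b)|\le C_j(A^{5/4}/B)^j$, which proves (i). For transverse $a$, apply Lemma \ref{lem:transverse} to $g=\overline{\psi_b}(x_0)$. By \eqref{eq:pure} we may take $N=1+Be^{-\lambda t}$, which proves (iii) and (iv). If $b$ is conormal, its phase is constant on each disc and we may take $N=1$. Together with (i), this proves (ii).

In the range of \eqref{eq:as} we have $G_{n_a}^3/B\le CA^{-1/4}$ and $e^{C_j\log^2n_a}\le C_j'A$. Proposition \ref{prop:moment} with $j$ large gives $\EE|M_{n_a}(a,b)|^2\le CA^{-140h}$ for each $s$. By \eqref{eq:crude}, \eqref{eq:interp} and Jensen's inequality,
\[
 \EE\|M_{n_a}(a,b)\|_k\le CA^{-35h+2(k+\ell)}.
\]
For each $a$ there are $O(A^{3m/2})$ indices $b$ in the range. So the expectation of $\sum_{a,b}A^{30h}\|M_{n_a}(a,b)\|_k$, summed over the range, is at most $C\sum_aA^{-3h}<\infty$. The sum is therefore finite almost surely.
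\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof1}
Fix an $\omega$ for which \eqref{eq:as} holds. The rest of the argument is deterministic.

\subsection{A renewal equation for the transfer operator}
For a measure $\nu$ on $\Lambda$, let $c(\nu)$ be the sequence $(\nu(\psi_a))_a$. For any sequence $c$ of polynomial growth, put $\langle J,c\rangle=\sum_aJ_ac_a$. Then $\langle J,c(\nu)\rangle=\nu(J)$.

For fixed $n$, ordinary integration by parts gives $|M_n(a,b)|\le C_{n,j}(A/B)^j$. So the matrix $L=L_s=M_1$ acts on sequences of polynomial growth. Since $\psi_a\circ T^n=\sum_bM_n(a,b)\psi_b$ on $\Lambda$ and $T(V)\subset\Lambda$, we have
\[
 L^n=M_n,\qquad L^nc(\nu)=c(T^n_*\nu),\qquad \langle J,L^nc\rangle=\langle J\circ T^n,c\rangle .
\]
If $c$ is finitely supported and $\rho_c=\sum_bc_b\overline{\psi_b}$, then
\begin{equation}
\label{eq:finite}
 (L^nc)_a=\int\psi_a\circ T^n\,\rho_c\,dx .
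\end{equation}

Define two weights by
\[
 \big(W_0(a),W_1(a)\big)=\begin{cases}(A^{17h},\,A^{29h})&\text{if $a$ is conormal,}\\ (A^{-8h},\,A^{-2h})&\text{if $a$ is transverse.}\end{cases}
\]
Let $\cX_i$ be the Banach space of sequences with $c_a/W_i(a)\to0$, normed by $\sup_a|c_a|/W_i(a)$. Finitely supported sequences are dense in both spaces, and $\cX_0\subset\cX_1$. Regular collections of measures are bounded in $\cX_0$. Also $|\langle J,c\rangle|\le C\|J\|_{C^{30h}}\|c\|_{\cX_1}$.

We follow each wave packet $a$ for its own time $n_a$. For complex $\zeta$ with $|\zeta|\le e^{1/\Theta}$, define matrices
\[
 \cB_s(\zeta)(a,b)=\sum_{t=1}^{n_a}\zeta^tM_t(a,b),\qquad \cK_s(\zeta)(a,b)=\zeta^{n_a}M_{n_a}(a,b).
\]

\begin{lemma}
\label{lem:compact}
The operators $\cB_s(\zeta):\cX_0\to\cX_1$ and $\cK_s(\zeta):\cX_1\to\cX_0$ are limits of finite matrices, in the $C^k$ norm of operator-valued functions of $s$, uniformly in $\zeta$. In particular they are compact, $C^k$ in $s$, and holomorphic in $|\zeta|<e^{1/\Theta}$.
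\end{lemma}

\begin{proof}
It suffices to show that
\[
 \sum_b\sup_\zeta\|\cB(a,b)\|_kW_0(b)=o(W_1(a)),\qquad \sum_b\sup_\zeta\|\cK(a,b)\|_kW_1(b)=o(W_0(a)),
\]
with every row sum finite. We have $\sum_{t\le n_a}|\zeta|^t\le CA$. So the entries are $O(A^{2k+1}B^k)$, where $A^{2k+1}=o(A^{2h})$. The entries covered by cases (i)--(iv) of Lemma \ref{lem:matrix} can be discarded. Since $h\ge m+k+1$, we have $\sum_{B\le N}B^{k+q}\le CN^{h+q}$ for $q\ge0$, and $\sum_{B\ge N}B^{k-q}\le CN^{h-q}$ for $q\ge h$.

Let $a$ be conormal. In both sums the transverse $b$ contribute $O(A^{2k+1})$. For $\cB$, the conormal $b$ with $B\le A^{3/2}$ contribute $O(A^{2k+1}A^{27h})=o(A^{29h})$. For $\cK$, those with $B\le A^{1/2}$ contribute $O(A^{2k+1}A^{15h})=o(A^{17h})$. By \eqref{eq:as}, those with $A^{1/2}\le B\le A^{3/2}$ contribute $O(A\cdot A^{-30h}A^{45h})=o(A^{17h})$.

Let $a$ be transverse. Only transverse $b$ remain. For $\cB$ they satisfy $B\ge A^{3/4}$, and contribute $O(A^{2k+1}A^{-21h/4})=o(A^{-2h})$. For $\cK$ they satisfy $B\ge A^{10}$, and contribute $O(A^{2k+1}A^{-10h})=o(A^{-8h})$.
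\end{proof}

Since $\cK_s(0)=0$, the analytic Fredholm theorem applies on $\cX_1$. It shows that $I-\cK_s(\zeta)$ is invertible outside a discrete subset of $|\zeta|<e^{1/\Theta}$, and that
\[
 \cR_s(\zeta)=(I-\cK_s(\zeta))^{-1}\cB_s(\zeta):\ \cX_0\to\cX_1
\]
is meromorphic, with principal parts of finite rank. It satisfies the renewal equation
\begin{equation}
\label{eq:renewal}
 \cR=\cB+\cK\cR .
\end{equation}
As $\cK$ takes values in $\cX_0$, the principal parts are bounded operators on $\cX_0$.

Let $\cR_n$ be the Taylor coefficients of $\cR$ at $0$, so that $\cR_0=0$. By \eqref{eq:renewal}, row $a$ of $\cR_n$ equals row $a$ of $M_n$ if $1\le n\le n_a$, and row $a$ of $M_{n_a}\cR_{n-n_a}$ if $n>n_a$. By induction $\cR_n=L^n$. Thus $\cR(\zeta)=\sum_{n\ge1}\zeta^nL^n$ near $0$.

For finitely supported $c$, the numbers \eqref{eq:finite} are bounded in $n$. So each coordinate of $\cR(\zeta)c$ is holomorphic in the open unit disc and is $O(1/(1-|\zeta|))$ there. By density, $\cR$ has no poles in this disc, and only simple poles on the unit circle. Subtract these poles and apply Cauchy's estimate. For each $s$ we obtain a finite subset $\cE$ of the unit circle, nonzero finite-rank operators $P_\alpha$ on $\cX_0$, and a number $\varrho>1$ such that
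\begin{equation}
\label{eq:expansion}
 \Big\|L^n-\sum_{\alpha\in\cE}\alpha^nP_\alpha\Big\|_{\cX_0\to\cX_1}\le C\varrho^{-n}.
\end{equation}

\subsection{Physical measures}
Fix $s$. Apply \eqref{eq:expansion} to $c(T_*\rho)$, which belongs to $\cX_0$ by \eqref{eq:regular}. For every $\alpha$ with $|\alpha|=1$, it follows that the bounded functions $\frac1N\sum_{n<N}\alpha^{-n}J\circ T^n$ converge weak-$*$ in $L^\infty(V)$. Call the limit $J^{\alpha}$, and let $\cF_\alpha$ be the space of these limits as $J$ varies. This space has finite dimension, because $P_\alpha$ has finite rank, and it is zero for $\alpha\notin\cE$. It is nonzero for $\alpha\in\cE$, since \eqref{eq:finite} gives
\begin{equation}
\label{eq:Palpha}
 (P_\alpha c)_a=\int(\psi_a)^\alpha\,\rho_c\,dx\qquad\text{for finitely supported }c .
\end{equation}

\emph{Products of limits.} Apply \eqref{eq:expansion} to the regular collection $J\cdot T^i_*\rho$, $i\ge1$. Averaging in $n$ identifies the coefficients, and we obtain
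\begin{equation}
\label{eq:two}
 \int(J\circ T^i)(H\circ T^{i+n})\,\rho\,dx=\sum_{\alpha\in\cE}\alpha^{n+i}\int(J\circ T^i)\,H^\alpha\rho\,dx+O(\varrho^{-n}),
\end{equation}
uniformly in $i\ge1$. Given $\alpha'\in\cE$, choose a polynomial $\sum_jq_jX^j$ that equals $1$ at $\alpha'$ and vanishes on the rest of $\cE$. Put $H_n=(\alpha')^{-n}\sum_jq_jH\circ T^{n+j}$. Then, uniformly in $i\ge1$,
\begin{equation}
\label{eq:filter}
 \int(JH_n)\circ T^i\,\rho\,dx=(\alpha')^i\int(J\circ T^i)\,H^{\alpha'}\rho\,dx+O(\varrho^{-n}).
\end{equation}
Multiply by $(\alpha\alpha')^{-i}$ and average over $i$. We find that $(JH_n)^{\alpha\alpha'}\to J^\alpha H^{\alpha'}$ as distributions when $n\to\infty$. Finite-dimensional spaces are closed, so $\cF_\alpha\cF_{\alpha'}\subset\cF_{\alpha\alpha'}$.

Powers of a nonzero function are nonzero. Hence the finite set $\cE$ is closed under powers, and consists of roots of unity. Taking $d$ with $\alpha^d=1$ on $\cE$, we obtain from \eqref{eq:expansion} the exponential convergence in part 1. Also, $\cF_1$ is a finite-dimensional unital subalgebra of $L^\infty(V)$. It is therefore spanned by the indicator functions of a partition of $V$, up to a null set, into sets $U_1,\dots,U_r$ of positive measure.

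\emph{Pointwise convergence.} Let $J$ be real, $\rho\ge0$, $\cA_NJ=\frac1N\sum_{n<N}J\circ T^n$, and $\bar J=J^1$. Put $e_i=\int(J\circ T^i)\bar J\rho\,dx$. The means of $e_i$ converge to $e=\int\bar J^2\rho\,dx$.

To get a rate, use \eqref{eq:filter} with $H=J$ and $\alpha'=1$. Since $\|JH_n\|_{C^{30h}}\le Ce^{Cn}$, \eqref{eq:expansion} shows that the mean over $i<N$ of the left side of \eqref{eq:filter} is within $Ce^{Cn}/N$ of its limit. Therefore
\[
 \frac1N\sum_{i<N}e_i=e+O\big(\varrho^{-n}+e^{Cn}/N\big)=e+O(N^{-c_1})
\]
for some $c_1\in(0,1)$, on taking $n$ to be a small multiple of $\log N$. Next, summing \eqref{eq:two} over $n$ and then summing by parts gives
\[
 \int(\cA_NJ)^2\rho\,dx=\frac2{N^2}\sum_{i<N}(N-i)\,e_i+O(1/N)=e+O(N^{-c_1}).
\]
Hence $\int(\cA_NJ-\bar J)^2\rho\,dx=O(N^{-c_1})$. This is summable along $N=j^q$ for an integer $q>1/c_1$, so $\cA_NJ\to\bar J$ almost everywhere along this sequence. Since $J$ is bounded and $(j+1)^q/j^q\to1$, the whole sequence converges almost everywhere.

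Apply this to a countable set of observables that is dense in $C(\overline V)$. Almost every point of $U_i$ then lies in the basin of the invariant probability measure $\mu_i$ defined by $\mu_i(J)=\bar J|_{U_i}$. Each indicator $1_{U_i}$ is of the form $\bar J$, so the $\mu_i$ are linearly independent. This proves part 1, with $r(s)=r$.

The Ces\`aro limit of $T^n_*\rho$ is $\sum_i(\int_{U_i}\rho\,dx)\mu_i$. As $\rho$ varies, these limits span the same space as the $\mu_i$. By \eqref{eq:regular}, $c(H\mu_i)\in\cX_0$ for every observable $H$. The vectors $c(\mu_i)$ are fixed by $L$, hence by $P_1$. By \eqref{eq:Palpha} and density, they span the range of $P_1$. Thus
\begin{equation}
\label{eq:rank}
 \operatorname{rank}P_1=r(s).
\end{equation}

\subsection{Smooth dependence on the parameters}
Fix $s_0$, and a point $\zeta_0$ with $0<|\zeta_0|\le1$. Let $\Gamma$ be a small circle about $\zeta_0$. We require that the closed disc it bounds lie in $0<|\zeta|<e^{1/\Theta}$, and that $I-\cK_{s_0}(\zeta)$ be invertible on that disc except possibly at $\zeta_0$. For $s$ near $s_0$ and $n\ge0$, define
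\[
 Q_n=-\frac1{2\pi\ii}\oint_\Gamma\zeta^{-n-1}\cR_s(\zeta)\,d\zeta,\qquad \Pi_s=Q_0 .
\]
By \eqref{eq:renewal} we may replace $\cR_s$ with $\cK_s\cR_s$ in the integral. So $\Pi_s$ is a $C^k$ family of finite-rank operators on $\cX_0$. At $s_0$ it equals $P_{1/\zeta_0}$ if $1/\zeta_0\in\cE$, and it is zero otherwise.

\begin{lemma}
\label{lem:projection}
The operator $\Pi_s$ is a projection, so its rank is constant near $s_0$. If $L_s\Pi_s=\Pi_s$, then $(1-\zeta)\cR_s(\zeta)$ has no pole inside $\Gamma$.
\end{lemma}

\begin{proof}
The identity $\cR(\zeta)=\zeta L+\zeta L\cR(\zeta)$ holds in each coordinate near $0$, and hence everywhere. Integrating it over $\Gamma$ gives $Q_{n+1}=LQ_n$, so $L^n\Pi=Q_n$. Summing the geometric series, we get
\[
 \cR(\zeta')\Pi=-\frac1{2\pi\ii}\oint_\Gamma\frac{\zeta'}{\zeta-\zeta'}\,\cR(\zeta)\,\frac{d\zeta}\zeta
\]
for small $\zeta'$, and by continuation for $\zeta'$ outside $\Gamma$. Integrating against $-d\zeta'/(2\pi\ii\zeta')$ over a slightly larger circle gives $\Pi^2=\Pi$.

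If $L\Pi=\Pi$, then all the $Q_n$ are equal. So $\oint_\Gamma\zeta^{-n-2}(1-\zeta)\cR(\zeta)\,d\zeta=0$ for all $n\ge0$. Polynomials in $1/\zeta$ realize arbitrary jets at finitely many nonzero points, so every principal part of $(1-\zeta)\cR$ inside $\Gamma$ vanishes.
\end{proof}

Take $\zeta_0=1$. By \eqref{eq:rank} and the lemma, $\Pi_s$ has rank $r(s_0)$. If $c\in\cX_0$ and $L_sc=c$, then $\cR_s(\zeta)c=\frac{\zeta}{1-\zeta}c$, so $\Pi_sc=c$. Hence the range of $\Pi_s$ contains the $r(s)$ independent vectors $c(\mu_i)$, and $r(s)\le r(s_0)$.

Suppose that $r(s)=r(s_0)$. Then these vectors span the range, so $L_s\Pi_s=\Pi_s$. By the lemma, the only pole of $\cR_s$ inside $\Gamma$ is at $1$. So $\Pi_s$ is the operator $P_1$ of the parameter $s$, and
\begin{equation}
\label{eq:response}
 \langle J\rangle_\rho(s)=\big\langle J,\ \Pi_s\,c\big((T_s)_*\rho\big)\big\rangle .
\end{equation}
The map $s\mapsto c((T_s)_*\rho)$ is $C^k$ into $\cX_0$. Indeed, its coordinate $a$ has $C^j(S)$ norm $O(A^j)$ for every $j$. For transverse $a$, its $C^k(S)$ norm decreases faster than any power of $A$, by \eqref{eq:regular} and \eqref{eq:interp}. In both cases the $C^k$ norm is $o(W_0(a))$. So the right side of \eqref{eq:response} is $C^k$ near $s_0$.

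In any nonempty open subset of $S$, the function $r$ is constant near each point where it attains its minimum over that subset. So $r$ is locally constant on an open dense set, and this set contains $\{r=1\}$. This proves part 2.

\subsection{Convergence of Ruelle's series}
By \eqref{eq:expansion} and \eqref{eq:Palpha}, a parameter is mixing exactly when $\cE=\{1\}$ and $r=1$. Let $s_0$ be such a parameter. Choose $\varrho\in(1,e^{1/\Theta})$ so that $I-\cK_{s_0}(\zeta)$ is invertible for $1<|\zeta|\le\varrho$. Surround the finitely many points of the closed unit disc where it is not invertible by small disjoint discs. For $s$ near $s_0$, the operator $I-\cK_s(\zeta)$ is invertible on the rest of $|\zeta|\le\varrho$.

The projection attached to each disc is zero, except the one at $\zeta=1$, whose range is spanned by $c(\mu_s)$. By Lemma \ref{lem:projection}, the only pole of $\cR_s$ in $|\zeta|\le\varrho$ is the simple pole at $1$. So $s$ is a mixing parameter, and the residue theorem gives
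\begin{equation}
\label{eq:cauchy}
 L_s^n=\Pi_s+\frac1{2\pi\ii}\oint_{|\zeta|=\varrho}\zeta^{-n-1}\cR_s(\zeta)\,d\zeta .
\end{equation}
The last term is $O(\varrho^{-n})$ in $C^k$ near $s_0$, as an operator from $\cX_0$ to $\cX_1$. Since $\langle1,Lc\rangle=\langle1,c\rangle$, we have $\Pi_sc=\langle1,c\rangle\,c(\mu_s)$. Applying \eqref{eq:cauchy} to $c((T_s)_*\rho)$ gives the convergence in $C^k$. Applying it to $c(H\mu_s)$ gives the decay of correlations.

Finally, $c(\mu_s)=\Pi_sc((T_s)_*\rho)$ for any probability density $\rho$. So it has a derivative $c'\in\cX_0$ in each parameter direction, and $\langle1,c'\rangle=0$. Differentiate the identity $\langle J,c(\mu_s)\rangle=\langle J\circ T_s^N,c(\mu_s)\rangle$. The chain rule and the invariance of $\mu_s$ give
\[
 \partial_s\,\mu_s(J)=\sum_{n<N}\int d(J\circ T_s^n)(T_sx)\cdot\partial_sT_s(x)\,d\mu_s(x)+\langle J,L_s^Nc'\rangle .
\]
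As $\Pi_sc'=0$, the remainder is $O(\varrho^{-N})$ by \eqref{eq:cauchy}. This proves \eqref{eq:ruelle} and completes the proof of Theorem \ref{thm:main}. \qed

\section{Proofs of Theorem \ref{thm:flow} and Corollary \ref{cor:driven}}
\label{sec:proof2}

\subsection{Perturbations of Anosov flows}
Recall that a \emph{$u$-Gibbs state} of a smooth partially hyperbolic diffeomorphism is an invariant probability measure with absolutely continuous conditional measures on strong unstable leaves. We use the following known facts.
\begin{enumerate}
\item[(a)] Local strong unstable leaves are smooth, with uniform bounds, and vary continuously with the base point \cite{hps}.
\item[(b)] Every weak limit of Ces\`aro averages of the iterates of a smooth probability density is a $u$-Gibbs state. Almost every ergodic component of a $u$-Gibbs state is a $u$-Gibbs state. The support of a $u$-Gibbs state is a union of strong unstable leaves. If $\mu$ is an ergodic $u$-Gibbs state, then for $\mu$-almost every $x$, Lebesgue-almost every point of the leaf of $x$ lies in the basin of $\mu$. See \cite{ps} and \cite[Section 11.2]{bdv}.
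\item[(c)] For a flow as in Theorem \ref{thm:flow}, the strong unstable foliation of every diffeomorphism $C^1$-close to $g^1$ has a unique minimal set \cite[Theorem 4.1]{hu}. Hence any two nonempty compact unions of strong unstable leaves intersect.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
There are $\lambda>0$ and a continuous Riemannian metric in which the strong unstable bundle $E^u$ is orthogonal to the weak stable bundle, $dg^1$ expands $E^u$ by at least $e^{2\lambda}$, and $dg^1$ does not expand the weak stable bundle. Let $u=\dim E^u$. The dimension $m$ in section \ref{sec:manifolds} does not depend on the metric, so we may first choose $\kappa>0$ satisfying \eqref{eq:gap}. For a sufficiently close smooth metric, the planes in a narrow cone about $E^u$ satisfy (D1)--(D3). This persists on a $C^1$ neighborhood $\mathcal U$ of $g^1$. We shrink $\mathcal U$ so that its elements are partially hyperbolic, have their strong unstable bundles in the cone, and satisfy (c).

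For sufficiently small $\varepsilon$, all the maps $T_s|_M$ lie in $\mathcal U$, and Theorem \ref{thm:main} applies. Fix an $\omega$ satisfying \eqref{eq:as} and any $s\in S$. Let $T=T_s|_M$, and take $d$ with $\alpha^d=1$ on $\cE$.

For $x\in M$, let $\nu_x$ be the probability measure on the local strong unstable leaf of $x$ whose density is proportional to a fixed smooth bump centered at $x$. By (a) and \eqref{eq:regular}, the measures $T_*\nu_x$ form a regular collection. By \eqref{eq:expansion}, $\nu_x(J\circ T^{dn})$ converges uniformly in $x$. Its limit $\Phi_J(x)$ is therefore continuous.

Let $\mu$ be an ergodic $u$-Gibbs state of $T^d$. By (b), $\Phi_J=\mu(J)$ holds $\mu$-almost everywhere, and hence on $\supp\mu$. By (b) and (c), the supports of any two such states intersect, so the states agree on every $J$. Thus $T^d$ has exactly one $u$-Gibbs state $\mu$.

For a smooth probability density $\rho$ on $M$, the measures $T^{dn}_*\rho$ converge by Theorem \ref{thm:main}. By (b), their limit is $\mu$. Applying this to $T^i_*\rho$ for $0\le i<d$ shows that $T^n_*\rho\to\mu$. Smooth densities on $V$ are mapped to smooth densities on $M$, so $s$ is a mixing parameter. Part 3 of Theorem \ref{thm:main} gives the remaining claims.
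\end{proof}

\subsection{Systems coupled to a fast variable}
\begin{proof}[Proof of Corollary \ref{cor:driven}]
Take $u=1$ and the cone of lines with $|\delta x|<|\delta\phi|$. There is a constant $C$, independent of $N$, such that the image $(\delta\phi',\delta x')$ of a vector in the closed cone satisfies $|\delta\phi'|\ge(N-C)|\delta\phi|$ and $|\delta x'|\le C|\delta\phi|$. So (D1) and (D2) hold with $\lambda=\log(N/2)$ for large $N$.

Modulo a line in the closed cone, a unit vector equals a vector $(0,\delta x)$ of length at most $\sqrt2$. The image of this vector is bounded independently of $N$. So (D3) holds with a $\kappa$ independent of $N$, and \eqref{eq:gap} holds for large $N$. Now apply Theorem \ref{thm:main} as in section \ref{sec:manifolds}.
\end{proof}

\section{Discussion and conclusion}
\label{sec:conclusion}
We have shown that, for typical families, a large gap at the top of the Lyapunov spectrum can replace uniform hyperbolicity in linear response theory. The gap plays two roles. Splitting off the dominant directions limits the growth of sensitivities to a rate proportional to $\kappa$. Expansion in those directions makes an orbit visit some small cube only once, except on a set whose measure decays at a rate proportional to $u\lambda$. At such a visit, the fine structure of a typical map smooths averages in the way that noise would.

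The proof also shows how the derivative can be computed. At a mixing parameter, the derivative of the finite-time average $\int J\circ T_s^n\rho\,dx$ differs from the linear response by $O(\varrho^{-n})$. Formula \eqref{eq:s3} writes this derivative as the integral of a function of size $O(G_n^3)$. Hence $N$ independent samples give a root-mean-square error $O(\varrho^{-n}+n^3e^{3\kappa n}N^{-1/2})$. The largest Lyapunov exponent, which controls the variance of the direct evaluation of Ruelle's series, does not appear. Only the $u$ dominant directions are split off, and the weakly unstable ones are left in the tangent equation. No angle between stable and unstable Oseledets subspaces enters the estimate.

The results have limits. The constant in \eqref{eq:gap} comes from wasteful estimates, and the condition is far from being met by turbulent flows or by the H\'enon map on its own. The conclusions hold for almost every perturbed family, hence for a dense set of families, but we do not prove that this set is open, and we cannot certify a given family. The perturbations do not preserve volume. When there are several physical measures, we do not know whether the nowhere dense set on which their number changes has measure zero. The main remaining question is how small the ratio $u\lambda/\kappa$ can be before typical linear response is lost.

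\end{document}
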